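\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\def\Z{\mathbb Z}\def\R{\mathbb R}\def\F{\mathbb F}\def\Sph{\mathbb S}
\def\CC{\mathscr C}\def\PP{\mathscr P}\def\OO{\mathscr O}\def\XX{\mathscr X}
\def\la{\langle M\rangle}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tcof}{tcof}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crly}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
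\newtheorem{ex}[thm]{Example}
\newenvironment{prf}{\par\noindent\textbf{Proof.\enspace}\ignorespaces}{~$\square$\par\medskip}
\numberwithin{equation}{section}

\title{The embedding conjecture up to a factor of two\\in almost all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The embedding conjecture predicts that Whitney's bound $2n$ for the embedding dimension of closed $n$-manifolds can be lowered by $\alpha(n)-1$, where $\alpha(n)$ is the number of ones in the binary expansion of $n$. We prove an explicit bound which, for all $n$ outside a set of density zero, lowers it by $(\frac12-o(1))\alpha(n)$. This determines the best possible improvement up to a factor of $2+o(1)$ in these dimensions. For spin, string and stably parallelisable manifolds the constant $\frac12$ becomes $\frac34$, $\frac78$ and $1$ respectively.
\end{abstract}

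\noindent{\small\textbf{Keywords.} embeddings; double points; Tate diagonal; Brown--Gitler spectra}

\part*{Introduction}

\section{Classical results}

A basic question of global singularity theory asks in which codimensions a given singularity or multisingularity can be avoided. Cobordism groups of singular maps address it up to cobordism. For example, Csépai \cite{cs} compares the oriented, unoriented and Wall versions of these groups by exact sequences, and computes the Wall cobordism groups of immersions of $n$-manifolds into $\R^{2n}$ and $\R^{2n-1}$. The present paper concerns the simplest multisingularity, the double point, and we remove it without changing the source manifold.

All manifolds are smooth. Let $\emb(n)$ be the least $m$ such that every closed $n$-manifold embeds into $\R^m$. Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. Whitney \cite{wh} proved $\emb(n)\le2n$. The normal Stiefel--Whitney classes of products of the spaces $\R P^{2^i}$ give
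\begin{equation}\label{lower}
\emb(n)\ge2n-\alpha(n)+1,
\end{equation}
and the \textit{embedding conjecture} states that equality holds. Brown \cite{br} proved that every closed $n$-manifold is cobordant to one that embeds in this dimension. Cohen \cite{co} proved that every closed $n$-manifold with $n>1$ immerses into $\R^{2n-\alpha(n)}$. The embedding conjecture itself is open; see \cite{sk}, \cite{me} and \cite{co2}.

The known upper bounds are far from (\ref{lower}). By Haefliger and Hirsch \cite{hh} and Massey \cite{ma} we have $\emb(n)\le2n-1$ if $n>4$ is not a power of $2$. Bausum \cite{ba} and Thomas \cite{th} gave conditions for embedding into $\R^{2n-2}$. Larger improvements are known for highly connected manifolds and for particular families such as projective spaces; see the survey \cite{sk}. We know of no published bound for $\emb(n)$ below $2n-2$.

We show that for almost all $n$ the difference $2n-\emb(n)$ has the conjectured order of magnitude. The precise statements are theorems \ref{t1} and \ref{t2} below.

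\section{Elimination of double points}

Our bounds depend on the binary expansions of the integers close to $n$.

\begin{defi}
Put $\alpha(m):=0$ for $m\le0$, and for $n\ge1$ put
$$\beta(n):=\min\{\alpha(m)\mid m\in\Z,\ |m-n|\le3\alpha(n)\}.$$
\end{defi}

\begin{defi}
A manifold $M$ is \textit{$j$-parallelisable up to a line bundle} if there is a real line bundle $L$ over $M$ such that $TM\oplus L$ is stably trivial over the $j$-skeleton.
\end{defi}

\begin{ex}\label{exj}
Every manifold has this property for $j=1$, with $L=\det TM$. Thus, as in \cite{cs}, the determinant bundle links the unoriented case to the oriented one. Spin manifolds have the property for $j=3$ and string manifolds for $j=7$, with $L$ trivial.
\end{ex}

\begin{main}\label{t1}
For all $n\ge1$ we have
$$\emb(n)\le2n-\tfrac12\beta(n)+5.$$
Consequently, as $n\to\infty$ outside a set of density zero,
$$\bigl(\tfrac12-o(1)\bigr)\alpha(n)\le2n-\emb(n)\le\alpha(n)-1,$$
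and $2n-\emb(n)$ has order of magnitude $\log n$.
\end{main}

This follows from the case $j=1$ of the next theorem.

\begin{main}\label{t2}
Let $j,t\ge1$ be integers and let $M$ be a closed $n$-manifold which is $j$-parallelisable up to a line bundle. Suppose that
\begin{equation}\label{hyp}
\alpha(m)>2(j+1)t\quad\text{for all integers }m\text{ with }n-5jt\le m\le n+t+1.
\end{equation}
Then $M$ embeds into $\R^{2n-2jt+3}$.
\end{main}

\begin{rmk}
These results fall short of the embedding conjecture in two ways. One is the factor $\frac12$. The other is that they say nothing if $n$ is very close to an integer with few binary ones, for example if $n=2^s-1$. Remark \ref{loss} shows where the losses occur. The proofs do not use Cohen's theorem.
\end{rmk}

In part \ref{p1} we express Haefliger's obstruction through the Tate diagonal and present it by finitely many untwisted cells. In part \ref{p2} we factor it through a universal spectrum built from smash products of infinite loop spaces with few homotopy groups. The homology of such a space is generated in degrees with few binary ones. We turn this into a statement about homotopy groups by multilinearising along simplicial spheres and passing through their skeleta one at a time. Each step lowers the relevant homological degree by one, but it does not raise the bound on the number of binary ones. This is why the final estimate is linear. Part \ref{p3} contains the proof of theorem \ref{t1} and further consequences.

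\subsection*{Conventions}

We work with $\infty$-categories, so limits and colimits are homotopy limits and colimits. Homology has coefficients in $\F_2$. We write $\Map$ for pointed mapping spaces, $\Hom$ for mapping spectra and $\Sph$ for the sphere spectrum. A spectrum or simplicial abelian group is \textit{$b$-connective} if $\pi_i=0$ for $i<b$. A spectrum is \textit{$w$-truncated} if $\pi_i=0$ for $i>w$.

Let $\sigma$ be the sign representation of the group $C_2$ of order two and $a\colon S^0\to S^\sigma$ the inclusion. A \textit{Borel spectrum} is a spectrum with a $C_2$-action. It is \textit{induced} if it has the form $C_{2+}\wedge B$. We use the following standard facts; see \cite{hhr} and \cite{ns}.
\begin{enumerate}
\item A genuine $C_2$-spectrum $E$ with geometric fixed points $\Phi E$ has a natural cofibre sequence
\begin{equation}\label{iso}
E_{hC_2}\to E^{C_2}\to\Phi E\to\Sigma E_{hC_2}.
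\end{equation}
The last map factors as $\Phi E\to E^{tC_2}\to\Sigma E_{hC_2}$. The Tate spectrum $E^{tC_2}$ and the map out of it depend only on the underlying Borel spectrum. The Tate construction vanishes on induced spectra, and $a$ induces equivalences on $\Phi$ and on Tate spectra.
\item The norm $NX$ of a spectrum $X$ is a genuine $C_2$-spectrum with underlying Borel spectrum $X\wedge X$ and with $\Phi NX\simeq X$. The resulting map $X\to(NX)^{tC_2}$ is the \textit{Tate diagonal}. For a finite pointed set $S$ we have $N(X\wedge S)\simeq NX\wedge NS$ naturally, where $NS=S\wedge S$.
\end{enumerate}

Throughout parts \ref{p1} and \ref{p2} we fix $M$, $n$, $j$ and $t$ as in theorem \ref{t2} and put
$$e:=jt-1,\qquad c:=2e+1.$$
We have to embed $M$ into $\R^{2n-(2e-1)}$. Note that (\ref{hyp}) implies $n>5e+5$.

\part{The obstruction}\label{p1}

\section{The double point class}

Let $Y_x:=\Sigma^nS^{-T_xM}$ for $x\in M$. This is a local system of sphere spectra, and $T:=\colim_{x\in M}Y_x$ is the connective Thom spectrum of the stable normal bundle. Let $u\in\pi_nT$ be the Pontryagin--Thom class. For a functor $G$ from spectra to a cocomplete stable $\infty$-category put
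$$G\la:=\cof\Bigl(\colim_{x\in M}G(Y_x)\to G(T)\Bigr).$$
This construction is exact in $G$. Define
$$Q:=N\la\quad\text{and}\quad\OO_i:=\pi_n\bigl((Q\wedge S^{(n-i)\sigma})_{hC_2}\bigr).$$
The map $a$ induces homomorphisms $a\colon\OO_i\to\OO_{i-1}$. The underlying spectrum of $Q$ is connective, and $\OO_i$ depends only on the Borel spectrum $\tau_{\le i}Q$.

Let $C\subset M\times M$ be the complement of an invariant open tubular neighbourhood of the diagonal. It is a compact free $C_2$-manifold. Now $NT$ is a Thom spectrum over $M\times M$, and $\colim_xNY_x$ is its restriction to the diagonal. Hence $\Phi Q=0$, and equivariant Atiyah duality identifies the dual of $C_+$ with $\Sigma^{-n-n\sigma}Q$. By (\ref{iso}) we obtain
$$[C_+,S^{(2n-i)\sigma}]^{C_2}\cong\pi_n\bigl((Q\wedge S^{(n-i)\sigma})^{C_2}\bigr)\cong\OO_i,$$
where the first group consists of stable equivariant maps.

\begin{defi}
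The \textit{double point class} $o_i\in\OO_i$ corresponds to the stable cohomotopy Euler class $C_+\to S^0\to S^{(2n-i)\sigma}$.
\end{defi}

This is the classical deleted product obstruction; compare \cite{me}. We have $ao_i=o_{i-1}$. Since $u$ is dual to $M_+\to S^0$, the class $o_i$ is represented by
\begin{equation}\label{oi}
S^n\xrightarrow{a^{2n-i}}S^{n+n\sigma}\wedge S^{(n-i)\sigma}\xrightarrow{N(u)}NT\wedge S^{(n-i)\sigma}\to Q\wedge S^{(n-i)\sigma}.
\end{equation}

\begin{lemma}\label{haef}
If $n\ge2i+3$ and $o_i=0$, then $M$ embeds into $\R^{2n-i}$.
\end{lemma}

\begin{prf}
Put $m:=2n-i$. A vector bundle of rank $m$ over a finite complex of dimension less than $2(m-1)$ has a nowhere zero section if its stable cohomotopy Euler class vanishes \cite[section 2]{cr}. Applied to the bundle $C\times_{C_2}m\sigma$ over $C/C_2$, this gives an equivariant map $M\times M\setminus\Delta\to S^{m-1}$. By Haefliger's theorem \cite{ha}, such a map yields an embedding into $\R^m$ provided that $2m\ge3(n+1)$. Both dimension conditions follow from $n\ge2i+3$.
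\end{prf}

\begin{lemma}\label{expo}
For $i\ge0$ the image of $a\colon\OO_i\to\OO_{i-1}$ is annihilated by $2^{i+1}$.
\end{lemma}

\begin{prf}
Let $[C_2]$ be the composition $\Sph\to C_{2+}\wedge\Sph\to\Sph$ of the transfer and the projection, and put $\varepsilon:=2-[C_2]$. Then $a[C_2]=0$, and $\varepsilon$ is null on induced spectra. The unit sphere of $(i+1)\sigma$ is the $i$-skeleton $E^i$ of $EC_2$. The spectrum $B:=E^i_+\wedge Q\wedge S^{(n-i)\sigma}$ has a filtration with $i+1$ induced quotients, so $\varepsilon^{i+1}$ is null on $B$. Since $Q$ is connective, $\pi_n(B_{hC_2})\to\OO_i$ is onto. Thus $2^{i+1}a=a\varepsilon^{i+1}=0$ on $\OO_i$.
\end{prf}

Next we truncate. Put
$$Q':=(N\circ\tau_{\le e})\la\quad\text{and}\quad I:=(\tau_{\le2e+1}Q)\wedge S^\sigma.$$
Here $Q'$ is a genuine $C_2$-spectrum with $\Phi Q'\simeq\tau_{\le e}\la$, and $I$ is a $(2e+2)$-truncated Borel spectrum. There is a natural map $Q\to Q'$.

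\begin{prop}\label{red}
There is a map of Borel spectra $\xi\colon Q'\to I$ with the following property. Let
$$\theta\colon\Phi Q'\to(Q')^{tC_2}\to I^{tC_2}$$
be the map it induces. If every element in the image of $\pi_{n+1}\theta$ is divisible by $2^c$, then $M$ embeds into $\R^{2n-(2e-1)}$.
\end{prop}

\begin{prf}
For a spectrum $X$ there is a natural cofibre sequence of Borel spectra
$$N(\tau_{>e}X)\to\fib(NX\to N\tau_{\le e}X)\to C_{2+}\wedge\tau_{>e}X\wedge\tau_{\le e}X.$$
Hence the fibre $D$ of $Q\to Q'$ lies in a cofibre sequence $D'\to D\to D''$, where $D'$ is $(2e+2)$-connective and $D''$ is induced. The map $D\to\tau_{\le2e+1}Q$ therefore factors through $D''$. Its composition with $a$ is null, because $a$ is null non-equivariantly. Thus $Q\to\tau_{\le2e+1}Q\xrightarrow aI$ extends to a map $\xi\colon Q'\to I$.

Put $k:=n-2e-1$. The class $u$ vanishes in $\pi_n\tau_{\le e}T=0$. So by (\ref{oi}) the image of $o_{2e+1}$ in $\pi_n((Q'\wedge S^{k\sigma})^{C_2})$ is zero. By (\ref{iso}) its image in $\pi_n((Q'\wedge S^{k\sigma})_{hC_2})$ is the boundary of some $v\in\pi_{n+1}\Phi Q'$. Applying $\xi$ we see that $o_{2e}=ao_{2e+1}$ is the image of $\theta(v)$ under
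$$\pi_{n+1}I^{tC_2}\cong\pi_{n+1}(I\wedge S^{k\sigma})^{tC_2}\to\pi_n\bigl((I\wedge S^{k\sigma})_{hC_2}\bigr)\cong\OO_{2e}.$$
If $\theta(v)$ is divisible by $2^c=2^{2e+1}$, then so is $o_{2e}$. Then $o_{2e-1}=0$ by lemma \ref{expo}, and lemma \ref{haef} applies.
\end{prf}

\section{A presentation with untwisted cells}

Let $\CC$ be the essentially small $\infty$-category of spectra with countable homotopy groups. By a \textit{presheaf} we mean a functor $P$ from $\CC^{\mathrm{op}}$ to spectra with $P(0)=0$. Presheaves form a stable $\infty$-category $\PP$. For $X\in\CC$ put
$$h_X:=\Sigma^\infty\Map(-,X).$$
The Yoneda lemma gives $\Hom(h_X,P)\simeq P(X)$. The functor $B\mapsto\Hom(-,B)$ from spectra to $\PP$ has a left adjoint $P\mapsto|P|$, the \textit{realisation}, and $|h_X|\simeq X$. Note that $X\mapsto h_X$ preserves the zero object but is not exact.

For a Borel spectrum $J$ define
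$$Z_J:=\Sigma^\infty\Map_{C_2}(N(-),J),$$
where $\Map_{C_2}$ is the space of maps of Borel spectra. A map $NX\to J$ gives $X\to(NX)^{tC_2}\to J^{tC_2}$. This defines a map $Z_J\to\Hom(-,J^{tC_2})$, and so a map
$$\lambda\colon|Z_J|\to J^{tC_2}$$
which is natural in $J$.

Write $\tau_{[b,b']}$ for the Postnikov section in degrees $b,\ldots,b'$ and put
$$X_p:=\Sigma^{p-t}\tau_{[jp,\,jp+j-1]}\Sph\quad(0\le p<t),\qquad X_t:=\tau_{\le e}T.$$

\begin{prop}\label{cells}
There are maps of presheaves
$$h_{X_t}=P_t\to P_{t-1}\to\ldots\to P_0\to Z_I$$
with the following properties:
\begin{itemize}
\item[(i)] the cofibre of $P_{p+1}\to P_p$ is $W_p\wedge h_{X_p}$ for some spectrum $W_p$,
\item[(ii)] $|P_0|\simeq\Phi Q'$, and the composition $|P_0|\to|Z_I|\xrightarrow\lambda I^{tC_2}$ is $\theta$.
\end{itemize}
\end{prop}

\begin{prf}
By the Yoneda lemma, $\xi$ is the same as a map of presheaves of pointed spaces
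$$\cof\Bigl(\colim_{x\in M}\Map(-,\tau_{\le e}Y_x)\to\Map(-,X_t)\Bigr)\to\Map_{C_2}(N(-),I).$$
Applying $\Sigma^\infty$ we get a map $P':=(h\circ\tau_{\le e})\la\to Z_I$. It satisfies (ii) by the naturality of the Tate diagonal. It remains to find $P_0$ as in (i) and a map $P_0\to P'$ which is an equivalence on realisations.

Write $Y_x=\Sigma^{-1}S^{L_x}\wedge Y'_x$. Then $Y'$ is a local system of sphere spectra which is constant over the $j$-skeleton of $M$. The spectrum $\tau_{[jp,jp+j-1]}\Sph$ has a $(j-1)$-truncated space of automorphisms, so the local system $\tau_{[jp,jp+j-1]}Y'$ is classified by a map to a $j$-truncated space. This map is null on the $j$-skeleton, hence null. Therefore the local systems
$$V_p:=\Sigma^{-1}\tau_{[jp,e]}Y'\quad(0\le p<t),\qquad V_t:=0$$
have constant quotients $V_p/V_{p+1}\simeq\Sigma^{t-1-p}X_p$.

By descending induction on $p$ we construct a $(t-1-p)$-dimensional cube $\XX_p$ of local systems with total cofibre $V_p$. Let $\XX_{t-1}$ be the constant system $X_{t-1}$. Given $\XX_{p+1}$, of dimension $i=t-2-p$, its total fibre is $\Sigma^{-i}V_{p+1}$. The attaching map $\Sigma^iX_p\to V_{p+1}$ of $V_p$ is thus a map from $X_p$ to this total fibre. Equivalently, it is a map to $\XX_{p+1}$ from the $i$-cube which has $X_p$ at the initial vertex and $0$ elsewhere. Let $\XX_p$ be this map, viewed as an $(i+1)$-cube.

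Now apply $h$ at every vertex and every point of $M$. We obtain local systems of presheaves $\tcof(h\XX_p)$ whose successive quotients are the constant systems $\Sigma^{t-1-p}h_{X_p}$. There are natural maps
$$S^{L_x}\wedge\tcof(h\XX_0)_x\to S^{L_x}\wedge h_{(V_0)_x}\to h_{S^{L_x}\wedge(V_0)_x}=h_{\tau_{\le e}Y_x},$$
and both are equivalences on realisations. Define
$$P_p:=\cof\Bigl(\colim_{x\in M}S^{L_x}\wedge\tcof(h\XX_p)_x\to h_{X_t}\Bigr).$$
Then (i) holds with $W_p$ the $(t-p)$-fold suspension of the Thom spectrum of $L$, and $|P_0|\to|P'|$ is an equivalence.
\end{prf}

\part{Vanishing of the obstruction}\label{p2}

\section{Homology of simplicial infinite loop spaces}

The function $\alpha$ enters through the following theorem of Goerss, Lannes and Morel \cite{glm}; see also \cite{go}. The spectra in it are suitably suspended duals of the Brown--Gitler spectra \cite{bg}.

\begin{thm}\label{glm}
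For each $m\ge1$ there is an $\alpha(m)$-connective spectrum $\mathbb T(m)$ such that, for every spectrum $G$, the group $[\mathbb T(m),G]$ surjects onto the degree-$m$ indecomposables of the Pontryagin ring $H_*(\Omega^\infty_0G)$.
\end{thm}

In particular, if $G$ is $w$-truncated, then this ring is generated in degrees $m$ with $\alpha(m)\le w$. We need a derived form of this statement. Its proof uses the derived functors of Dold and Puppe \cite{dp}, and the idea of evaluating functors of finite pointed sets on simplicial spheres is the one used by Pirashvili \cite{pi}.

\begin{defi}
A simplicial spectrum $G_\bullet$ is \textit{additively $\rho$-connective} if the simplicial abelian group $A(G_\bullet)$ is $\rho$-connective for every additive functor $A$ from the homotopy category of spectra to abelian groups.
\end{defi}

\begin{lemma}\label{addi}
Let $S_\bullet$ be a simplicial finite pointed set whose realisation is $S^\rho$, where $\rho\ge1$. The following simplicial spectra are additively $\rho$-connective:
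\begin{itemize}
\item[(i)] $G\wedge S_\bullet$ for any spectrum $G$,
\item[(ii)] $(G\wedge NS_\bullet)^{hC_2}$ for any Borel spectrum $G$.
\end{itemize}
\end{lemma}

\begin{prf}
For (i) we have $A(G\wedge S_\bullet)=A(G)\otimes\tilde\Z[S_\bullet]$. For (ii), the diagonal $S_\bullet\to NS_\bullet$ is in each degree a split inclusion of pointed $C_2$-sets, and the quotient $\bar S_\bullet$ is free away from the base point. So there is an exact sequence
$$0\to A(G^{hC_2})\otimes\tilde\Z[S_\bullet]\to A\bigl((G\wedge NS_\bullet)^{hC_2}\bigr)\to A(G)\otimes_{\Z[C_2]}\tilde\Z[\bar S_\bullet]\to0.$$
The reduced chain complex of $\bar S_\bullet$ consists of free $\Z[C_2]$-modules and is acyclic below degree $\rho$. Hence both outer terms are $\rho$-connective.
\end{prf}

\begin{lemma}\label{sparse}
Let $w\ge0$ and $\rho\ge1$, and let $G_\bullet$ be an additively $\rho$-connective simplicial spectrum all of whose terms are $w$-truncated. Then the simplicial vector space $\tilde H_m(\Omega^\infty G_\bullet)$ is $\rho$-connective for all $m$. It is $2\rho$-connective if $\alpha(m)>w$.
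\end{lemma}

\begin{prf}
We have naturally $H_*(\Omega^\infty G)=\F_2[\pi_0G]\otimes H$, where $H:=H_*(\Omega_0^\infty G)$. For $m=0$ the claim holds because the simplicial set $\pi_0G_\bullet$ is $(\rho-1)$-connected. Tensoring with a simplicial vector space does not lower connectivity, so for $m>0$ it is enough to consider $H$.

Filter $H$ by the powers of its augmentation ideal. The associated graded Hopf algebra is commutative and primitively generated. By \cite[section 6]{mm} it is the restricted enveloping algebra of its space of primitives $\mathfrak g(G)=\bigoplus_{i>0}\mathfrak g_i(G)$, where $i$ is the homological degree. The Poincaré--Birkhoff--Witt filtration of this algebra has as associated graded the exterior algebra $\Lambda(\mathfrak g(G))$. Therefore $H_m$ has a finite filtration, natural in $G$, whose quotients are sums of terms
\begin{equation}\label{lam}
\bigotimes_i\Lambda^{l_i}(\mathfrak g_i(G)),\qquad\sum_iil_i=m.
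\end{equation}

Each functor $\mathfrak g_i$ preserves finite products, hence is additive. So $\mathfrak g_i(G_\bullet)$ is $\rho$-connective. Moreover, $\mathfrak g(G)$ is spanned by iterated squares of algebra generators, and doubling a degree does not change $\alpha$. Thus theorem \ref{glm} gives $\mathfrak g_i(G_\bullet)=0$ if $\alpha(i)>w$.

A $\rho$-connective simplicial vector space is simplicially homotopy equivalent to one that vanishes in degrees below $\rho$. Hence $\Lambda^l$ preserves $\rho$-connectivity for $l>0$, which proves the first claim.

If $l=2^{k_1}+\ldots+2^{k_s}$ with distinct exponents, then $\Lambda^l$ is a natural retract of $\Lambda^{2^{k_1}}\otimes\ldots\otimes\Lambda^{2^{k_s}}$. Indeed, comultiplication followed by multiplication is multiplication by an odd multinomial coefficient. By the Künneth theorem the term (\ref{lam}) evaluated on $G_\bullet$ is therefore $\rho\sum_i\alpha(l_i)$-connective. If this term is non-zero, then
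$$\alpha(m)\le\sum_i\alpha(i)\alpha(l_i)\le w\sum_i\alpha(l_i).$$
So $\alpha(m)>w$ forces $\sum_i\alpha(l_i)\ge2$, which proves the second claim.
\end{prf}

The next lemma takes us from such vanishing statements to homotopy groups. We write $\sk_kB_\bullet$ for the $k$-th stage of the skeleton filtration of the colimit of a simplicial spectrum $B_\bullet$.

\begin{lemma}\label{ghost}
Let $B_\bullet$ be a simplicial spectrum with a finite filtration that has $r$ quotients. Let $q\in\Z$ and $R\ge0$. Suppose that each quotient $D_\bullet$ satisfies
$$\pi_k(\pi_{q-k}D_\bullet)=0\quad\text{for all }k<R+r.$$
Then $\pi_q\sk_RB_\bullet\to\pi_q\sk_{R+r}B_\bullet$ is zero.
\end{lemma}

\begin{prf}
In the skeleton spectral sequence of $\sk_{i+1}D_\bullet$ we have $E^2_{k,q-k}=\pi_k(\pi_{q-k}D_\bullet)$ for $k\le i$. The image of $\pi_q\sk_iD_\bullet$ in $\pi_q\sk_{i+1}D_\bullet$ is built from subquotients of these groups, so it is zero for $i<R+r$.

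The functors $\sk_i$ are exact. An element of $\pi_q\sk_RB_\bullet$ vanishes in $\sk_{R+1}$ of the top quotient, so its image in $\sk_{R+1}B_\bullet$ comes from the previous stage of the filtration. After $r$ such steps it is zero.
\end{prf}

\section{A universal presheaf}

We now factor the map $P_0\to Z_I$ through a universal presheaf with the same cells. This presheaf depends on $t$ finite pointed sets, which lets us multilinearise it in the manner of Goodwillie \cite{gw}.

For a finite pointed set $S$ let $P\mapsto P\odot S$ be the left adjoint of $P\mapsto P(-\wedge S)$. It is functorial in $S$, and $h_X\odot S\simeq h_{X\wedge S}$. Smashing a map $NX\to J$ with $NS$ gives $Z_J\to Z_{J\wedge NS}(-\wedge S)$. Its adjoint is a map
\begin{equation}\label{zs}
Z_J\odot S\to Z_{J\wedge NS}
\end{equation}
which is natural in $J$ and $S$.

Let $\mathbf S=(S_0,\ldots,S_{t-1})$ be a tuple of finite pointed sets. Write $S_{[p,q)}:=S_p\wedge\ldots\wedge S_{q-1}$, the empty smash product being $S^0$, and put
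$$Z_p:=Z_{I\wedge NS_{[p,t)}}.$$

\begin{defi}
We define presheaves $U_p=U_p(\mathbf S)$ with maps $U_p\to Z_p$ by descending induction. Let $U_t:=h_{X_t}$, with the map to $Z_t=Z_I$ from proposition \ref{cells}. For $p<t$, (\ref{zs}) gives a map $U_{p+1}\odot S_p\to Z_p$. Put
\begin{align*}
K_p&:=\fib\bigl((U_{p+1}\odot S_p)(X_p)\to Z_p(X_p)\bigr),\\
U_p&:=\cof\bigl(K_p\wedge h_{X_p}\to U_{p+1}\odot S_p\bigr).
\end{align*}
The canonical null-homotopy of $K_p\to Z_p(X_p)$ defines the map $U_p\to Z_p$.
\end{defi}

All of this is functorial in $\mathbf S$. We put $U(\mathbf S):=|U_0(\mathbf S)|$ and obtain a natural map
\begin{equation}\label{mu}
\mu\colon U(\mathbf S)\to|Z_0|\xrightarrow\lambda(I\wedge NS_{[0,t)})^{tC_2}.
\end{equation}
Let $\mathbf1:=(S^0,\ldots,S^0)$.

\begin{lemma}\label{univ}
The map $\theta$ factors through $\mu\colon U(\mathbf1)\to I^{tC_2}$.
\end{lemma}

\begin{prf}
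We construct maps $P_p\to U_p(\mathbf1)$ over $Z_I$, starting with the identity for $p=t$. The presheaf $P_p$ is the cofibre of a map $\Sigma^{-1}W_p\wedge h_{X_p}\to P_{p+1}$, and $P_p\to Z_I$ provides a null-homotopy of its composition to $Z_I$. Given $P_{p+1}\to U_{p+1}(\mathbf1)$ over $Z_I$, the Yoneda lemma turns these data into a map $\Sigma^{-1}W_p\to K_p$. Passing to cofibres gives $P_p\to U_p(\mathbf1)$ over $Z_I$. Now use proposition \ref{cells}(ii).
\end{prf}

Next we describe the pieces of $U(\mathbf S)$. For $0\le p<q\le t$ define the pointed spaces
$$A_{pq}:=\Map(X_p,X_q\wedge S_{[p,q)}),\qquad A_p:=\Map_{C_2}(NX_p,I\wedge NS_{[p,t)}),$$
and put $A_t:=S^0$. For a chain $\mathbf p=(p_0<\ldots<p_s)$ in $\{0,\ldots,t\}$ put
$$B_{\mathbf p}(\mathbf S):=S_{[0,p_0)}\wedge A_{p_0p_1}\wedge\ldots\wedge A_{p_{s-1}p_s}\wedge A_{p_s}.$$
Each of the sets $S_0,\ldots,S_{t-1}$ is used in exactly one factor.

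\begin{lemma}\label{filt}
The spectrum $U(\mathbf S)$ has a filtration, natural in $\mathbf S$, with quotients
$$\gr_sU(\mathbf S)\simeq\bigvee_{\mathbf p=(p_0<\ldots<p_s)}\Sigma^sX_{p_0}\wedge B_{\mathbf p}(\mathbf S),\qquad s=0,\ldots,t.$$
In particular $U(\mathbf S)=0$ if one of the sets $S_i$ is a point.
\end{lemma}

\begin{prf}
Put $F_{-1}U_p:=0$. For $s\ge0$ put $F_sU_t:=U_t$ and, for $p<t$,
\begin{align*}
F_sK_p&:=\fib\bigl((F_{s-1}U_{p+1}\odot S_p)(X_p)\to Z_p(X_p)\bigr),\\
F_sU_p&:=\cof\bigl(F_sK_p\wedge h_{X_p}\to F_sU_{p+1}\odot S_p\bigr).
\end{align*}
Then $F_sU_p=U_p$ for $s\ge t-p$. The map in the second line factors through $F_{s-1}U_{p+1}\odot S_p$, compatibly in $s$, so it is naturally null on the quotients. Hence
\begin{align*}
\gr_0U_p&\simeq(\gr_0U_{p+1}\odot S_p)\vee\bigl(Z_p(X_p)\wedge h_{X_p}\bigr),\\
\gr_sU_p&\simeq(\gr_sU_{p+1}\odot S_p)\vee\bigl(\Sigma(\gr_{s-1}U_{p+1}\odot S_p)(X_p)\wedge h_{X_p}\bigr)\quad(s\ge1).
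\end{align*}
By induction $\gr_sU_p$ is the wedge, over the chains with $p_0\ge p$, of the presheaves
$$\Sigma^sA_{p_0p_1}\wedge\ldots\wedge A_{p_{s-1}p_s}\wedge A_{p_s}\wedge h_{X_{p_0}\wedge S_{[p,p_0)}}.$$
Take $p=0$ and realise.
\end{prf}

\section{Proof of theorem \ref{t2}}

Put
$$r:=4e+2,\qquad R:=rt.$$
Let $\mathbf S_\bullet$ be the simplicial tuple all of whose entries are the simplicial sphere $\Delta^r/\partial\Delta^r$. Then $S_{[p,q)}$ becomes a simplicial set of dimension $r(q-p)$ with realisation $S^{r(q-p)}$.

\begin{lemma}\label{chain}
For every chain $\mathbf p$ the simplicial vector space $\tilde H_m(B_{\mathbf p}(\mathbf S_\bullet))$ is $R$-connective. It is $(R+r)$-connective if $\alpha(m)>2(j+1)t$.
\end{lemma}

\begin{prf}
For $p<t$ the homotopy groups of $X_p$ lie in degrees $b_p,\ldots,b_p+j-1$, where $b_p:=(j+1)p-t$. The spectrum $X_t$ is $e$-truncated and $I$ is $(2e+2)$-truncated. We have
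$$A_{pq}=\Omega^\infty\bigl(\Hom(X_p,X_q)\wedge S_{[p,q)}\bigr),\qquad A_p=\Omega^\infty\bigl(\Hom(NX_p,I)\wedge NS_{[p,t)}\bigr)^{hC_2}.$$
For finite pointed sets $S_i$ the spectra in these formulas are truncated in the following degrees:
\begin{align*}
A_{pq}\ (q<t)&:& b_q+j-1-b_p&=(j+1)(q-p)+j-1,\\
A_{pt}&:& e-b_p&=(j+1)(t-p)-1,\\
A_p\ (p<t)&:& 2e+2-2b_p&=2(j+1)(t-p).
\end{align*}
So if such a factor uses $l\ge1$ of the sets $S_i$, then its spectrum is $2(j+1)l$-truncated. By lemmas \ref{addi} and \ref{sparse}, its reduced homology in degree $m'$ is $rl$-connective, and it is $(rl+r)$-connective if $\alpha(m')>2(j+1)l$. The same holds for the discrete factor $S_{[0,p_0)}$ with $l=p_0$, since its homology is concentrated in degree $m'=0$.

The numbers $l$ of the factors add up to $t$, so the Künneth theorem gives the first claim. Suppose now that $\alpha(m)>2(j+1)t$. The function $\alpha$ is subadditive, so in each Künneth summand some factor has $\alpha(m')>2(j+1)l$. This gives the second claim.
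\end{prf}

\begin{prop}\label{van}
The map $\mu\wedge\Sph/2^c\colon U(\mathbf1)\wedge\Sph/2^c\to I^{tC_2}\wedge\Sph/2^c$ is zero on $\pi_{n+1}$.
\end{prop}

\begin{prf}
Put $B_\bullet:=U(\mathbf S_\bullet)\wedge\Sph/2^c$ and $q:=n+1+R$.

\medskip\noindent I. \textit{The map $\pi_q\sk_RB_\bullet\to\pi_q\sk_{R+r}B_\bullet$ is zero.}\medskip

Refine the filtration of lemma \ref{filt} by the Postnikov filtrations of the spectra $\Sigma^sX_{p_0}$. For $s=0$ this takes $e+1$ steps. For each $s\ge1$ we have $p_0<t$, so it takes $j$ steps. Altogether we get $e+1+jt=2e+2$ quotients. Since $s\le t-p_0$, the homotopy groups of each $\Sigma^sX_{p_0}$ lie in degrees between $-t$ and $e$.

The Moore spectrum $\Sph/2^c$ has a filtration with $c$ quotients $\Sph/2$. The smash product of the two filtrations is a filtration of $B_\bullet$ with $(2e+2)+c-1=r$ quotients. An Eilenberg--Mac\,Lane spectrum smashed with $\Sph/2$ is an $H\F_2$-module. So each quotient is a finite wedge of terms
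$$D_\bullet=H\wedge B_{\mathbf p}(\mathbf S_\bullet),$$
where $H$ is an $H\F_2$-module with homotopy groups in degrees between $-t$ and $e+1$. For such a term
$$\pi_k(\pi_{q-k}D_\bullet)\cong\bigoplus_{b=-t}^{e+1}\pi_bH\otimes\pi_k\tilde H_{q-k-b}(B_{\mathbf p}(\mathbf S_\bullet)).$$
This vanishes for $k<R$ by lemma \ref{chain}. If $R\le k<R+r$, then $m:=q-k-b$ satisfies
$$n-5jt\le n+1-(r-1)-(e+1)\le m\le n+1+t.$$
So $\alpha(m)>2(j+1)t$ by (\ref{hyp}), and the group vanishes by lemma \ref{chain} again. Now lemma \ref{ghost} applies.

\medskip\noindent II. \textit{Assembly.}\medskip

Both sides of (\ref{mu}) vanish if some $S_i$ is a point. So they have assembly maps, and these form a square which commutes naturally in $\mathbf S$:
$$\begin{array}{ccc}
U(\mathbf1)\wedge S_{[0,t)}&\longrightarrow&U(\mathbf S)\\
\big\downarrow&&\big\downarrow\\
I^{tC_2}\wedge S_{[0,t)}&\longrightarrow&(I\wedge NS_{[0,t)})^{tC_2}.
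\end{array}$$
The lower map is induced by the diagonal $S_{[0,t)}\to NS_{[0,t)}$. It is an equivalence, since the quotient by the diagonal is induced.

Substitute $\mathbf S_\bullet$, smash with $\Sph/2^c$ and pass to colimits. The left vertical map becomes $\Sigma^R(\mu\wedge\Sph/2^c)$. The simplicial set $S_{[0,t)}$ has dimension $R$, so the upper map factors through $\sk_RB_\bullet$. By step I the upper map is therefore zero on $\pi_q$. As the lower map is an equivalence, the left vertical map is zero on $\pi_q=\pi_{n+1+R}$ as well.
\end{prf}

By lemma \ref{univ} and proposition \ref{van}, every element in the image of $\pi_{n+1}\theta$ vanishes in $\pi_{n+1}(I^{tC_2}\wedge\Sph/2^c)$. This means that it is divisible by $2^c$. By proposition \ref{red} the manifold $M$ embeds in dimension $2n-(2e-1)=2n-2jt+3$, and theorem \ref{t2} is proved.

\begin{rmk}\label{loss}
To remove the twisting by the normal bundle, proposition \ref{cells} uses a cell $X_0$ in degree $-t$. This raises the bound in lemma \ref{chain} from $2e+2=2jt$ to $2(j+1)t$, which causes the factor $\frac12$ for $j=1$. The same negative degrees make the interval in (\ref{hyp}) reach up to $n+t+1$.
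\end{rmk}

\part{Consequences and applications}\label{p3}

\section{Explicit bounds}

\begin{crly}\label{cj}
A closed $n$-manifold which is $j$-parallelisable up to a line bundle embeds into a Euclidean space of dimension at most
$$2n-\frac j{j+1}\beta(n)+2j+3.$$
\end{crly}

\begin{prf}
Put $t:=\lfloor(\beta(n)-1)/(2j+2)\rfloor$. If $t\le0$, then $\beta(n)\le2j+2$ and Whitney's theorem suffices. Otherwise $2(j+1)t<\beta(n)$ and $t+1\le5jt\le3\beta(n)\le3\alpha(n)$, so (\ref{hyp}) holds. Since $t\ge\beta(n)/(2j+2)-1$, theorem \ref{t2} gives the claim.
\end{prf}

By example \ref{exj}, the case $j=1$ is the first assertion of theorem \ref{t1}. The other cases give the following.

\begin{crly}
A closed $n$-manifold $M$ embeds into a Euclidean space of dimension at most
\begin{enumerate}
\item $2n-\frac34\beta(n)+9$ if $M$ is spin,
\item $2n-\frac78\beta(n)+17$ if $M$ is string,
\item $2n-\beta(n)+7$ if $M$ is stably parallelisable.
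\end{enumerate}
\end{crly}

\begin{prf}
The first two claims are corollary \ref{cj} for $j=3$ and $j=7$. For the third we may assume $\beta(n)\ge5$ by Whitney's theorem. Then apply theorem \ref{t2} with $t=1$ and $j=\lfloor(\beta(n)-3)/2\rfloor$.
\end{prf}

\begin{rmk}
Let $k\ge n-\frac12\beta(n)+5$. Since the source manifold is not changed, every $n$-dimensional cobordism class with any stable normal structure is represented by a codimension-$k$ embedding into Euclidean space. This applies in particular to the oriented and Wall structures of \cite{cs}.
\end{rmk}

\section{Almost all dimensions}

\begin{prop}\label{dens}
As $n\to\infty$ outside a set of density zero we have
$$\alpha(n)=\bigl(\tfrac12+o(1)\bigr)\log_2n\quad\text{and}\quad\beta(n)\ge\alpha(n)-O(\log\log n).$$
\end{prop}

\begin{prf}
The first claim is the law of large numbers for binary digits. For the second, let $2^{k-1}\le n<2^k$ and put $b:=\lceil2\log_2k\rceil$. The proportion of such $n$ within distance $3k$ of a multiple of $2^b$ is $O(1/k)$. For any other $n$, every $m$ with $|m-n|\le3\alpha(n)$ agrees with $n$ outside the last $b$ binary digits. Hence $\beta(n)\ge\alpha(n)-b$.
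\end{prf}

Together with corollary \ref{cj} and the lower bound (\ref{lower}), this completes the proof of theorem \ref{t1}.

\begin{ex}
Let $n=(4^s-1)/3$. Its binary digits alternate and $\alpha(n)=s$. Adding or subtracting at most $3s$ changes only the last $O(\log s)$ digits, so
$$\tfrac12s-O(\log s)\le2n-\emb(n)\le s-1.$$
\end{ex}

\end{document}
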